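# Tight Labels for Steiner Connectivity under Vertex Faults

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be an $n$-vertex graph with $k$ terminals. We assign labels of $4k^{1-1/f}+O(f\log^5 n)$ bits to the vertices so that the labels of any set $F$ of at most $f$ vertices determine how many components of $G-F$ contain a terminal. The construction is deterministic and takes polynomial time. We also show that $\Omega(k^{1-1/f}+f+\log n)$ bits are needed just to decide whether $F$ separates the terminals. This determines the optimal length up to an absolute constant when $k^{1-1/f}\ge f\log^4 n$, and up to a polylogarithmic factor for all parameters. The main ingredient is a deterministic scheme for pairwise connectivity under $f$ vertex faults with $O(f\log^5 n)$-bit labels. It improves the previous bound of $\tilde O(f^2)$ and is optimal up to a polylogarithmic factor.

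## 1. Introduction

Let $G=(V,E)$ be a simple undirected graph on $n$ vertices, let $U\subseteq V$ be a set of $k$ terminals, and let $f\le n$. We consider two labeling problems. In both, the decoder sees only the stated labels.

* **Steiner connectivity.** Given the labels of a nonempty set $F\subseteq V$ with $|F|\le f$, decide whether two terminals outside $F$ are disconnected in $G-F$. The case $U=V$ is *global connectivity*.
* **Pairwise connectivity.** Given the labels of $F$ and of $s,t\notin F$, decide whether $s$ and $t$ are connected in $G-F$.

Throughout, $\tilde O$ hides powers of $\log n$ only.

### Previous results

Parter, Petruschka and Pettie [PPP24] gave pairwise labels of length $\mathrm{poly}(f,\log n)$ and a lower bound of $\Omega(f+\log n)$. Long, Pettie and Saranurak [LPS25] achieved $O(f^4\log^{7.5}n)$ bits deterministically and $O(f^2\log^6 n)$ bits with randomization. Long [Lon26] recently achieved $\tilde O(f^2)$ bits deterministically.

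For global connectivity, [LPS25] proved a lower bound of $\Omega(n^{1-1/f}/f)$, which gives $\Omega(k^{1-1/f}/f)$ for the Steiner problem. Jiang, Parter and Petruschka [JPP25] gave global labels of $n^{1-1/f}\,\mathrm{poly}(f,\log n)$ bits. They asked whether deterministic labels shorter than $\tilde O(fn)$ exist when $f=\Omega(\log n)$.

Bhanja and Petruschka [BP25] gave Steiner labels of $k^{1-1/f}\,\mathrm{poly}(f,\log n)$ bits. Each of their labels holds $O(k^{1-1/f})$ pairwise labels. Their bound is therefore $O(k^{1-1/f}f^4\log^{7.5}n)$, and it becomes $\tilde O(f^2k^{1-1/f})$ with the labels of [Lon26]. To our knowledge these are the best previous bounds.

### New results

**Theorem 1.** For every $G$, $U$ and $f\ge2$, a deterministic polynomial-time algorithm computes labels of at most
$$4k^{1-1/f}+O(f\log^5 n)$$
bits with the following property. From the labels of any nonempty $F\subseteq V$ with $|F|\le f$, one can compute in polynomial time the number of components of $G-F$ that contain a terminal.

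**Theorem 2.** For every $G$ and $f\ge1$, a deterministic polynomial-time algorithm computes pairwise connectivity labels of $O(f\log^5 n)$ bits. Queries take $\mathrm{poly}(f,\log n)$ time.

In both theorems, $\log^5 n$ improves to $\log^4 n$ if the construction time is unrestricted. Both extend to mixed vertex and edge faults by subdividing every edge.

**Theorem 3.** Let $n$ be at least a suitable absolute constant, and let $2\le k,f\le n$. Every Steiner connectivity labeling scheme for graphs with at most $n$ vertices and at most $k$ terminals needs labels of $\Omega(k^{1-1/f}+f+\log n)$ bits. The bound $\Omega(k^{1-1/f})$ holds already for global connectivity on at most $k$ vertices.

| Problem | Previous upper bound | New upper bound | Previous lower bound | New lower bound |
|---|---|---|---|---|
| Steiner | $\tilde O(f^2k^{1-1/f})$ | $4k^{1-1/f}+O(f\log^5n)$ | $\Omega(k^{1-1/f}/f)$ | $\Omega(k^{1-1/f}+f+\log n)$ |
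| Pairwise | $\tilde O(f^2)$ | $O(f\log^5 n)$ | $\Omega(f+\log n)$ | unchanged |

All hidden constants are absolute. So the optimal Steiner label length is $\Theta(k^{1-1/f})$ whenever $k^{1-1/f}\ge f\log^4 n$. Outside that range, a gap of at most $O(\log^4 n)$ remains.

For global connectivity, the optimal length is $\Theta(n^{1-1/f})$ for all $2\le f\le n/\log^4 n$. Indeed, $n^{1-1/f}\ge\sqrt n$ always holds, and $n^{1-1/f}\ge n/2$ when $f\ge\log_2 n$. For every $f$ the length is $\tilde O(n)$, which answers the question of [JPP25].

### Approach and credit

We partition $V$ into *bags* arranged in a forest of logarithmic depth, with three properties:

* Each subtree has only $\tilde O(f)$ outside neighbors.
* After any $f$ faults, all but $\tilde O(f)$ vertices of a bag lie in one component.
* Each fault cuts the bags into only $O(\log n)$ further intervals, and each interval stays within one component.

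It then suffices to store one linear sketch of $\tilde O(f)$ bits per interval endpoint. The sketch either lists the neighbors of an interval or certifies that the interval lies in the dominant component of its bag. This proves Theorem 2.

The components that this procedure misses are whole subtrees whose neighborhoods lie inside $F$. Counting them reduces to counting the edges contained in $F$ in a hypergraph with at most $k$ edges. This costs $4k^{1-1/f}+O(f\log n)$ more bits. Thus the pairwise label length is added to $k^{1-1/f}$, whereas in [BP25] it is multiplied by it.

We build on several known ideas.

* Hierarchies with low-degree trees and shortcut cliques come from Duan and Pettie [DP20], and were brought to labeling in [PPP24, LPS25]. Our local search for separators follows [LPS25]. The way a cluster inherits its dominant component is related to the propagation of heaviness in [Lon26].
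* The bags form an *unbreakable decomposition* [CLPPS19]. Such decompositions were used for vertex-failure oracles in [PSSTV22, LLPSW26], and logarithmic depth was obtained in [ALLLS25]. We give our own construction because we need polynomial time for all $f$, together with low-degree trees.
* Lemma 4 is a version of the Fürer–Raghavachari argument [FR94]. Lemma 5 uses spreading constraints [ENRS99] and region growing [GVY96].
* Lemma 7 combines dyadic search [CM05] with Reed–Solomon syndromes, which were used for edge-fault labels in [IEWM23].
* The first lower-bound construction is a sparser version of the one in [PPP24, LPS25].

The proofs are self-contained apart from textbook facts such as polynomial-time linear programming.

**Notation.** $N(C)$ is the set of vertices outside $C$ that have a neighbor in $C$ in the graph $G$. Components are identified with their vertex sets. "Compute" means compute in deterministic polynomial time.

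## 2. Stable separators

**Lemma 4.** Given a connected graph $H$ and a nonempty set $X\subseteq V(H)$, one can compute either

* a tree in $H$ of maximum degree at most 3 that contains $X$, or
* a set $Z$ such that at least $|Z|+2$ components of $H-Z$ meet $X$.

*Proof.* Maintain a forest $T\subseteq H$ of maximum degree at most 3 that contains $X$, and in which every vertex of degree at most 1 belongs to $X$. Start with $T=(X,\emptyset)$. While $T$ is disconnected, run the following phase. It either reduces the number of trees or outputs $Z$.

The phase maintains a set $Z$ of degree-3 vertices of $T$ and disjoint *blobs* $A\subseteq V(H)\setminus Z$. The sets $A\cap V(T)$ are exactly the components of $T-Z$.

For each blob $A$ and each $v\in A$, we also store a way to *free* $v$. This is a tree in $H[A]$ containing $(A\cap V(T))\cup\{v\}$ whose substitution for $T[A\cap V(T)]$ keeps all degrees at most 3 and gives $v$ degree at most 2. Freeing changes no degree outside $A$, so it can be done in different blobs independently.

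Initially $Z$ consists of all degree-3 vertices, the blobs are the components of $T-Z$, and freeing changes nothing.

Suppose $H-Z$ contains a path between different blobs. Take a shortest such path $P$, with ends $a,a'$. Its interior avoids all blobs, and hence avoids $T$. Obtain $T'$ from $T$ by freeing $a$ and $a'$ and adding $P$. Then $T'$ has maximum degree at most 3. There are two cases.

* *The two blobs meet different trees of $T$.* Then $T'$ is a forest with fewer trees. Repeatedly delete its leaves outside $X$, take the result as the new $T$, and end the phase.
* *They meet the same tree.* Then $T'$ has a unique cycle. Let $Z'$ be the set of vertices of $Z$ on this cycle. It is nonempty, because no edge of $T$ joins two blobs. Keep $T$ unchanged and remove $Z'$ from $Z$. Merge $Z'$, $V(P)$ and all blobs joined to $Z'$ by an edge of $T$ into one blob. This blob contains the cycle and meets $V(T)$ in one component of the new $T-Z$. A vertex of an old blob is freed as before. A vertex $v$ in $Z'$ or in the interior of $P$ is freed by passing to $T'$ and deleting a cycle edge at $v$.

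The second case shrinks $Z$. So if the first case never occurs, we reach a state in which distinct blobs lie in distinct components of $H-Z$.

In that state, contract each component of $T-Z$ in $T$. A tree with $j$ vertices of $Z$ now has at least $j$ nodes of degree 3, so it has at least $j+1$ nodes of degree at most 1. Each such node is a component of $T-Z$ containing a vertex of $T$-degree at most 1, and that vertex is in $X$. Since $T$ has at least two trees, at least $|Z|+2$ blobs meet $X$. Output $Z$. ∎

Let $\Gamma\subseteq V$ induce a connected subgraph $H=G[\Gamma]$. A *test* consists of an indexed family $\mathcal S$ of at most $n$ nonempty subsets of $\Gamma$ and a threshold $a>0$. The *score* of $C\subseteq\Gamma$ is the number of members of $\mathcal S$ that meet $C$. The *size test* uses all singletons and $a=|\Gamma|/2$.

Fix one or two tests, one of which is the size test. Call $C$ *large* if its score exceeds $a$ in every test, and *huge* if its score exceeds $3a/2$ in every test. Both properties pass to supersets. For any $F$, the graph $H-F$ has at most one large component. If it has none, "the large component" means the empty set.

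Put $\beta=6\lceil\ln(n+1)\rceil$ and $\alpha=2\beta$.

**Lemma 5.** If $\Gamma$ is huge, one can compute a nonempty set $X\subseteq\Gamma$ and a tree $T\subseteq H$ such that:

(a) no component of $H-X$ is huge;

(b) for every $F\subseteq\Gamma$, at most $\alpha|F|$ vertices of $X$ lie outside the large component of $H-F$;

(c) $T$ contains $X$ and has maximum degree at most 3.

With unrestricted time, the same holds with $\alpha=1$.

*Proof.* Start with $X=\Gamma$ and maintain (a). Since $\Gamma$ is huge, (a) forces $X\neq\emptyset$.

*Improving sets.* For $Z\subseteq\Gamma$, let $D(Z)$ be the set of vertices of $X$ that do not lie in a huge component of $H-Z$. Call $Z$ *improving* if $|D(Z)|>|Z|$. In that case $X'=(X\setminus D(Z))\cup Z$ is smaller than $X$.

The set $X'$ also satisfies (a). A huge component of $H-X'$ would lie inside a huge component of $H-Z$. It would therefore avoid $D(Z)$, and so avoid $X$, contradicting (a) for $X$.

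It thus suffices to find an improving set or to certify (b) and (c). There are at most $n$ improvements.

*The tree.* Apply Lemma 4. If it returns a set $Z$, then $|D(Z)|\ge|Z|+1$, because at most one component is huge. So $Z$ is improving. Otherwise we have (c).

*A linear program.* Fix a test $(\mathcal S,a)$. For vertex lengths $x_v\ge0$, let $d(b,S)$ be the least total length of a path in $H$ from $b$ to $S$, counting both ends. Consider the program
$$\max\ \sum_{b\in X}y_b-\beta\sum_{v\in\Gamma}x_v$$
subject to $x\ge0$, $0\le y\le1$ and
$$\sum_{S\in\mathcal S}\max\{0,\ y_b-d(b,S)\}\le a\,y_b\qquad(b\in X).\tag{1}$$
This is a linear program of polynomial size. To write it as one, add variables $\delta_{bv}$ with $\delta_{bb}\le x_b$ and $\delta_{bv}\le\delta_{bu}+x_v$ for adjacent $u,v$. Add variables $\zeta_{bS}\ge0$ with $\zeta_{bS}\ge y_b-\delta_{bv}$ for all $v\in S$. Replace (1) by $\sum_S\zeta_{bS}\le ay_b$.

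Given $F\subseteq\Gamma$, let $x$ be its indicator vector. Let $y_b=1$ if $b$ lies in $F$ or in a component of $H-F$ of score at most $a$, and let $y_b=0$ otherwise. This solution is feasible. Hence, if the optimum is not positive, there are at most $\beta|F|$ such vertices $b$. If this holds for every test, then (b) follows.

*Rounding.* Suppose some test has a solution $(x,y)$ of positive value. We find an improving set. Let $W=\sum_vx_v$.

Starting from $H$, repeat the following while the remaining graph contains some $b\in X$ with $y_b>0$. Choose such a $b$ with $y_b$ maximum. Let $d'(v)$ be the distance from $b$ to $v$ in the remaining graph, again counting both ends. For $t\ge 0$ put
$$C_t=\{v:d'(v)\le t\},\qquad Z_t=\{v:d'(v)-x_v\le t<d'(v)\}.$$
Then $b\in C_t\cup Z_t$, and every remaining neighbor of $C_t$ lies in $Z_t$.

We claim that some $t\in[0,y_b/3]$ satisfies
$$y_b|Z_t|\le\frac\beta2\Big(\frac Wn+x(C_t\cup Z_t)\Big).\tag{2}$$
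If $W=0$, then $Z_t$ is empty and (2) holds. Otherwise let $\nu(t)=W/n+\int_0^t|Z_s|\,ds$. We have
$$\nu(t)\le W/n+x(C_t\cup Z_t)\le(n+1)\,\nu(0).$$
If (2) failed throughout the interval, then $\nu'/\nu>3\ln(n+1)/y_b$ at all but finitely many points. This would give $\nu(y_b/3)>(n+1)\nu(0)$, a contradiction.

There are only $O(n)$ distinct pairs $(C_t,Z_t)$, so we can find such a $t$. Delete $C_t\cup Z_t$. Every $S$ that meets $C_t$ contributes at least $2y_b/3$ to (1). So $C_t$ has score at most $3a/2$ and is not huge.

Let $(C^i,Z^i)$ be the pair deleted in round $i$, let $\eta_i$ be the $y$-value of its center, and let $m_i=|X\cap(C^i\cup Z^i)|$. There are at most $n$ rounds and the deleted sets are disjoint. By (2) and the choice of centers,
$$\sum_i\eta_i|Z^i|\le\beta W<\sum_by_b\le\sum_i\eta_im_i.$$
The $\eta_i$ are positive and nonincreasing. By summation by parts, some $j$ satisfies $\sum_{i\le j}m_i>\sum_{i\le j}|Z^i|$.

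Put $Z=Z^1\cup\dots\cup Z^j$. No edge joins two different sets $C^i$, so for $i\le j$ all neighbors of $C^i$ in $H$ lie in $Z$. Thus $C^i$ is a union of components of $H-Z$, none of which is huge. Therefore $|D(Z)|\ge\sum_{i\le j}m_i>|Z|$, and $Z$ is improving.

*Unrestricted time.* Take a smallest $X$ satisfying (a). It has no improving set. This gives (b) with $\alpha=1$, and Lemma 4 gives (c). ∎

## 3. The hierarchy

A *hierarchy* is a rooted forest of connected vertex sets, called *clusters*. The roots are the components of $G$. Each cluster $\Gamma$ has a nonempty *core* $X_\Gamma\subseteq\Gamma$, and its children are the components of $G[\Gamma]-X_\Gamma$. The cores partition $V$. The definition gives:

**(H0)** $N(\Gamma)$ lies in the union of the cores of the proper ancestors of $\Gamma$. If $\Gamma$ has a parent, then $N(\Gamma)$ meets the parent's core.

Some clusters, including all roots, will be *leaders*. The others are *followers*. Let $R(\Gamma)$ be the smallest leader containing $\Gamma$. The *bag* of a leader $R$ is
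$$B_R=\bigcup_{\Gamma:\,R(\Gamma)=R}X_\Gamma .$$
The bags also partition $V$. Set
$$h=2\lfloor\log_{4/3}n\rfloor+2,\qquad q=\alpha fh,\qquad\sigma=2qh.$$

**Proposition 6.** One can compute a hierarchy and leaders such that:

**(H1)** Each vertex lies in at most $h$ clusters. Each core $X_\Gamma$ lies on a tree $T_\Gamma\subseteq G[\Gamma]$ of maximum degree at most 3.

**(H2)** $|N(R)|\le\sigma$ for every leader $R$.

**(H3)** For every $F$ with $|F|\le f$ and every leader $R$, there is a set $\mathrm{Dom}(R)$, either empty or a component of $G-F$, with $|B_R\setminus \mathrm{Dom}(R)|\le q$. Moreover, $\mathrm{Dom}(R)$ contains every cluster $\Gamma$ with $R(\Gamma)=R$ and $\Gamma\cap F=\emptyset$.

*Proof.* We build the hierarchy from the roots down. A child $C$ of $\Gamma$ is made a leader if and only if $|N(C)\cap R(\Gamma)|\le2q$. Cores and their trees are chosen as follows.

If $\Gamma$ is a leader, obtain $X_\Gamma$ from Lemma 5 with the size test alone.

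If $\Gamma$ is a follower, let $R=R(\Gamma)$. Define the *boundary test* by the family $(N(w)\cap\Gamma)_{w\in N(\Gamma)\cap R}$ and the threshold $q$. In this test, the score of $C$ is $|N(C)\cap(R\setminus\Gamma)|$. The score of $\Gamma$ exceeds $2q$, so Lemma 5 applies with both tests. Let $Y$ be the set it returns.

* **Case 1:** $|Y|\le\alpha f$. Put $X_\Gamma=Y$.
* **Case 2:** $|Y|>\alpha f$. Obtain $X_\Gamma$ from Lemma 5 with the size test alone.

*Proof of (H1).* A child $C$ with $|C|>\frac34|\Gamma|$ can occur only in Case 1. Since $C$ is not huge, we then have
$$|N(C)\cap R|\le\tfrac32q+|Y|\le2q.$$
So $C$ is a leader, and its children have size at most $\frac34|C|$. Thus sizes shrink by a factor of $3/4$ every two levels, which gives the bound $h$. The trees come from Lemma 5(c).

*Proof of (H2).* Let $C$ be a leader with parent $\Gamma$, and put $R=R(\Gamma)$. Then $N(C)\subseteq(N(C)\cap R)\cup N(R)$, so $|N(C)|\le2q+|N(R)|$. Roots have no neighbors, and the bound follows by induction.

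*Proof of (H3).* Fix $F$ and $R$. For each $\Gamma$ with $R(\Gamma)=R$, let $M_\Gamma$ be the large component of $G[\Gamma]-F$. Here "large" refers to the size test if $\Gamma=R$, and to both tests if $\Gamma$ is a follower. We claim that
$$|X_\Gamma\setminus M_\Gamma|\le\alpha|F\cap\Gamma|.\tag{3}$$
For the leader and in Case 1, this is Lemma 5(b). In Case 2, Lemma 5(b) for $Y$ shows that $M_\Gamma\ne\emptyset$, since $|Y|>\alpha f$. So $M_\Gamma$ is the unique component with more than $|\Gamma|/2$ vertices, and Lemma 5(b) for $X_\Gamma$ gives (3).

Let $D$ be the union of the sets $X_\Gamma\setminus M_\Gamma$ over these clusters. By (3) and (H1), $|D|\le\alpha fh=q$.

Let $\mathrm{Dom}(R)$ be the component of $G-F$ containing $M_R$, or the empty set if $M_R=\emptyset$. We show by induction on depth that $M_\Gamma\subseteq\mathrm{Dom}(R)$.

Let $\Gamma$ be a follower with $M_\Gamma\ne\emptyset$. Then $M_\Gamma$ has more than $q$ neighbors in $R\setminus\Gamma$, so one of them, say $w$, is outside $D$. By (H0), $w\in X_{\Gamma'}$ for a proper ancestor $\Gamma'$ of $\Gamma$. Since $w\in R$, we have $R(\Gamma')=R$. Hence $w\in M_{\Gamma'}\subseteq\mathrm{Dom}(R)$, and so $M_\Gamma\subseteq\mathrm{Dom}(R)$.

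It follows that $B_R\setminus\mathrm{Dom}(R)\subseteq D$. Finally, if $\Gamma\cap F=\emptyset$, then $M_\Gamma=\Gamma$. ∎

## 4. Pairwise labels

### 4.1 An exact sketch for nonnegative vectors

Fix a prime $p$ with $3n^3<p\le6n^3$.

**Lemma 7.** There is an explicit linear map $\mathrm{sk}:\mathbb F_p^n\to\mathbb F_p^{O(q\log n)}$ with the following property. Let $c$ be a nonnegative integer vector whose entries sum to less than $p$. From $\mathrm{sk}(c)$ one can decide whether $c$ has at most $q$ nonzero entries, and if so recover $c$, in $\mathrm{poly}(q,\log n)$ time.

*Proof.* Pad $c$ with zeros to length $2^L<2n$. For $0\le j\le L$, split the coordinates into $2^j$ equal consecutive blocks, and let $c_j(i)$ be the sum of block $i$. The sketch consists of the values
$$\sum_{i=1}^{2^j} i^r\,c_j(i)\bmod p\qquad(0\le j\le L,\ \ 0\le r<2q).$$

The sketch contains $c_0$. Suppose we know $c_j$ and it has at most $q$ nonzero entries. By nonnegativity, $c_{j+1}$ is supported on the at most $2q$ halves of the corresponding blocks. Its entries there solve a nonsingular Vandermonde system over $\mathbb F_p$. They are less than $p$, so we recover them as integers.

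If some $c_j$ has more than $q$ nonzero entries, then so does $c$, and we stop. Otherwise we reach $c_L=c$. ∎

### 4.2 The labels

**Ordering.** Number the vertices $1,\dots,n$ so that every bag and every core is an interval. Within $X_\Gamma$, use a depth-first preorder of $T_\Gamma$.

If $v,v+1\in X_\Gamma$, let $P_v$ be the path between them in $T_\Gamma$. The core vertices below any edge of $T_\Gamma$ are consecutive, so that edge lies on at most two of these paths. Each vertex therefore lies on at most six of the paths of $\Gamma$.

**Links.** The *links* form a multiset of vertex sets. There is one link $\{u,v\}$ for each edge $uv$, and one link $N(C)$ for each leader $C$. Let $\lambda(v,w)$ be the number of links containing both $v$ and $w$, where $v=w$ is allowed. Note that $\sum_{v,w}\lambda(v,w)\le 2n^2+n^3<p$.

Call a cluster *terminal* if it meets $U$. For Theorem 2 alone, take $U=\emptyset$.

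**Summaries.** For $v\in B_R$, the *summary* $\Sigma(v)$ is a vector over $\mathbb F_p$ with three parts:

1. the sketch of the vector that equals $\lambda(v,\cdot)$ on $B_R$ and is zero elsewhere;
2. the values $\lambda(v,w)$ for $w\in N(R)$, in increasing order of $w$, padded with zeros to length $\sigma$;
3. the number of terminal leaders $C$ with $v\in N(C)$, plus 1 if $v\in U$.

**Breakpoints.** A position $i\in\{0,\dots,n\}$ denotes the gap between vertices $i$ and $i+1$. The *breakpoints* of a vertex $x$ are $x-1$ and $x$, together with the following for every cluster $\Gamma\ni x$:

* the two gaps bounding $X_\Gamma$;
* the two gaps bounding $B_{R(\Gamma)}$;
* every $v$ such that $v,v+1\in X_\Gamma$ and $x\in P_v$.

A vertex has at most $10h+2$ breakpoints.

**Records.** The *record* of a leader $R$ consists of the endpoints of the interval $B_R$, the list $N(R)$, and a bit saying whether $R$ is terminal. The interval identifies $R$.

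**The label of $x$** stores:

* the parameters $n,f,p,q$ and the number $x$;
* the record of every leader containing $x$;
* every breakpoint $i$ of $x$, together with the prefix sum $\sum_{v\le i}\Sigma(v)$.

A summary has $O(q\log n+\sigma)=O(\alpha f\log^2n)$ entries of $O(\log n)$ bits each, and a record obeys the same bound. A label holds $O(\log n)$ of each. Its length is therefore
$$O(\alpha f\log^4n).\tag{4}$$
This is $O(f\log^5 n)$ for the polynomial-time construction and $O(f\log^4 n)$ when $\alpha=1$.

### 4.3 The structure of $G-F$

Let $Q$ be the set of vertices whose labels are given. So $Q=F\cup\{s,t\}$ for a pairwise query, and $Q=F$ for a Steiner query. We use the following terms.

* A leader is *open* if it meets $Q$, and *closed* otherwise. The decoder has the records of all open leaders.
* A vertex is *active* if it lies in the bag of an open leader and is not in $F$. Let $A$ be the set of active vertices. Note that $Q\setminus F\subseteq A$.
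* A link is *live* if it comes from an edge or from a closed leader.

**Lemma 8.**

(i) The components of $G-(F\cup A)$ are exactly the inclusion-maximal closed leaders.

(ii) Two active vertices are connected in $G-F$ if and only if they are joined by a sequence of active vertices in which consecutive vertices share a live link.

(iii) Suppose $v$ and $w$ share a link. Then, after possibly swapping them, some leader $R$ has $v\in B_R$ and $w\in B_R\cup N(R)$.

*Proof.* (i) A vertex outside $F\cup A$ lies in the bag of a closed leader, and hence in a maximal closed leader $C$. Any such $C$ is connected and avoids $F$. It also avoids $A$, because all leaders inside it are closed. All leaders strictly containing $C$ are open, so (H0) gives $N(C)\subseteq F\cup A$.

(ii) A closed leader is connected and avoids $F$. So active vertices that share a live link are connected in $G-F$.

Conversely, consider two consecutive active vertices on a path in $G-F$. Either they are adjacent, or by (i) the subpath between them lies in one closed leader $C$. In the latter case both belong to the live link $N(C)$.

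(iii) Let $v\in X_\Gamma$ and $w\in X_{\Gamma'}$. For either kind of link, (H0) shows that $\Gamma$ and $\Gamma'$ are nested. Say $\Gamma\subseteq\Gamma'$. For either kind of link we then have $w\in\Gamma\cup N(\Gamma)$.

Put $R=R(\Gamma)$. If $\Gamma'\subseteq R$, then $w\in B_R$. Otherwise $\Gamma'$ is a proper ancestor of $R$, so $w\notin R$ and therefore $w\in N(R)$. ∎

Cut the bags of the open leaders at all breakpoints of all vertices of $Q$. Every $x\in F$ becomes a singleton interval, which we discard. The remaining intervals are the *pieces*. There are $O(f\log n)$ pieces, they partition $A$, and the decoder knows them.

**Lemma 9.** Each piece lies in a single component of $G-F$.

*Proof.* Let $I\subseteq B_R$ be a piece.

Suppose first that $I$ meets a core $X_\Gamma$ with $\Gamma\cap F\ne\emptyset$. The gaps bounding $X_\Gamma$ are breakpoints, so $I\subseteq X_\Gamma$. If $v,v+1\in I$, then $v$ is not a breakpoint, so the path $P_v\subseteq G[\Gamma]$ avoids $F$. Hence $I$ lies in one component.

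Otherwise, every vertex of $I$ lies in a cluster $\Gamma$ with $R(\Gamma)=R$ and $\Gamma\cap F=\emptyset$. Then $I\subseteq\mathrm{Dom}(R)$ by (H3). ∎

### 4.4 The decoder

For a piece $I\subseteq B_R$, define
$$c_I(w)=\sum_{\text{live links } e\,\ni\, w}|e\cap I|
=\sum_{v\in I}\lambda(v,w)-\sum_{\substack{C\text{ open leader}\\ w\in N(C)}}|N(C)\cap I|.\tag{5}$$
This vector is nonnegative, and its entries sum to less than $p$. We have $c_I(w)>0$ exactly when $w$ shares a live link with a vertex of $I$.

The decoder obtains $\sum_{v\in I}\Sigma(v)$ as the difference of two stored prefix sums. It knows the subtracted term in (5) explicitly, from the records of the open leaders. By linearity, it obtains the values of $c_I$ on $N(R)$ and the sketch of the restriction of $c_I$ to $B_R$.

Call $I$ *dense* if $c_I$ has more than $q$ nonzero entries in $B_R$. By Lemma 7, the decoder either learns that $I$ is dense or recovers $c_I$ on $B_R$.

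It then builds a graph on the pieces, using three rules for each piece $I\subseteq B_R$:

1. Join $I$ to the piece of every active $w\in N(R)$ with $c_I(w)>0$.
2. If $I$ is not dense, join it to the piece of every active $w\in B_R$ with $c_I(w)>0$.
3. If $I$ is dense, join it to all other dense pieces in $B_R$.

**Lemma 10.** Two pieces are connected in this graph if and only if they lie in the same component of $G-F$.

*Proof.* Rules 1 and 2 join pieces of the same component, by Lemmas 8(ii) and 9.

For Rule 3, let $I$ be dense. Since $|B_R\setminus\mathrm{Dom}(R)|\le q$, some $w\in B_R\cap\mathrm{Dom}(R)$ has $c_I(w)>0$. This vertex is active and shares a live link with a vertex of $I$. So $I\subseteq\mathrm{Dom}(R)$. Thus all dense pieces of $B_R$ lie in the same component.

For the converse, by Lemma 8(ii) it suffices to consider active vertices $v,w$ in different pieces that share a live link. By Lemma 8(iii), we may assume $v\in B_R$ and $w\in B_R\cup N(R)$. If $w\in N(R)$, Rule 1 joins their pieces. If $w\in B_R$, Rule 2 joins them unless both are dense, and in that case Rule 3 does. ∎

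**Proof of Theorem 2.** The vertices $s$ and $t$ are active, so Lemma 10 answers the query. The label length is given by (4). The construction takes polynomial time, and decoding takes $\mathrm{poly}(f,\log n)$ time. ∎

## 5. Counting hyperedges inside a query set

**Lemma 11.** Let $f\ge2$ and $1\le k\le n$. Let $\mathcal E$ be a multiset of at most $k$ nonempty subsets of $V$, each of size at most $f$. One can compute labels of $4k^{1-1/f}+O(f\log n)$ bits such that the labels of any $F\subseteq V$ determine the number of members of $\mathcal E$ contained in $F$.

*Proof.* Assign each member of $\mathcal E$ to one of its vertices, called its *owner*. The *load* of a vertex is the number of members it owns.

While some member contains a vertex whose load is at least 2 below that of its owner, reassign the member to that vertex. Each step lowers the sum of squared loads, so there are at most $k^2$ steps.

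Now rank the vertices by nonincreasing load, and name each vertex by its rank. The label of $v$ stores $k$, $f$, its rank, its load, and the members it owns. A member contained in $F$ has its owner in $F$, so these labels determine the count. It remains to encode the owned members compactly.

One owned member is written explicitly, using $O(f\log n)$ bits. Suppose $v$ owns $d\ge1$ further members. Every vertex in these members has load at least $d$, so it has rank at most $m=\lfloor k/d\rfloor$. Each of these members also contains $v$. So each is one of
$$J=\sum_{j\le f-1}\binom{m-1}{j}$$
possible sets, and together they form one of at most $\binom{J+d}{d}$ multisets. We store the index of this multiset. Standard ranking of combinations encodes and decodes the index in polynomial time.

Put $K=k^{1-1/f}$. We show that $\ln\binom{J+d}{d}\le(2+\ln2)K$. This suffices, because $(2+\ln 2)/\ln 2<4$.

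*Case $d\le K$.* Let $z=k^{-1/f}\le1$. Then $z^{-(f-1)}=K$ and $zm\le K/d$, so
$$J\le z^{-(f-1)}(1+z)^m\le Ke^{K/d}.$$
Therefore
$$\ln\binom{J+d}{d}\le d+d\ln\Big(1+\frac Jd\Big)\le d+K+d\ln\Big(1+\frac Kd\Big)\le(2+\ln2)K.$$
The last step uses $1+u\le2^u$ for $u=K/d\ge1$.

*Case $d>K$.* Here $m\le k/d<k^{1/f}$. A set counted by $J$ can be written as an $(f-1)$-tuple over $m-1$ vertices and a blank symbol. Hence
$$J\le m^{f-1}\le k^{(f-2)/f}\cdot\frac kd=\frac{K^2}{d}.$$
By Vandermonde's identity,
$$\binom{J+d}{d}=\sum_j\binom Jj\binom dj\le\sum_j\Big(\frac{K^j}{j!}\Big)^2\le e^{2K}.\qquad∎$$

## 6. Proof of Theorem 1

For each terminal cluster that has a terminal child, choose one such child and call it *preferred*.

There are at most $k$ non-preferred terminal clusters. To see this, start at one of them and follow preferred children as far as possible. The path ends at a cluster whose core contains a terminal. Different starting clusters give disjoint paths, and hence different terminals.

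Let $\mathcal E$ be the multiset of the sets $N(C)$, taken over all non-preferred terminal leaders $C$ with $1\le|N(C)|\le f$. Then $|\mathcal E|\le k$.

The label of $x$ consists of:

1. its label from Section 4;
2. its label from Lemma 11 for $\mathcal E$;
3. the number of terminal roots;
4. for each cluster $\Gamma\ni x$, the record of the preferred child of $\Gamma$, if that child exists and is a leader.

Item 4 adds at most $h$ records. So the total length is $4k^{1-1/f}+O(\alpha f\log^4n)$, as required.

To answer a query, take $Q=F$ and count two kinds of components separately.

**Components that contain an active vertex.** Lemma 10 gives these components as classes of pieces. For a piece $I$, take the third part of $\sum_{v\in I}\Sigma(v)$ and subtract $|I\cap N(C)|$ for every open terminal leader $C$. The result is
$$\tau_I=|I\cap U|+\sum_{C\text{ closed terminal leader}}|I\cap N(C)|.$$
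This is less than $p$, so the decoder knows it exactly.

We claim that such a component contains a terminal if and only if one of its pieces has $\tau_I>0$. If $\tau_I>0$, then $I$ contains a terminal or is adjacent to a closed terminal leader. Such a leader is connected and avoids $F$, so the component contains a terminal in both cases.

Conversely, let $u$ be a terminal in the component. If $u$ is active, its piece has $\tau_I>0$. Otherwise, by Lemma 8(i), $u$ lies in a maximal closed leader $C$, and $N(C)\subseteq F\cup A$. The component contains an active vertex, so $C$ has an active neighbor in the component. The piece of that neighbor has $\tau_I>0$.

**Components with no active vertex.** By Lemma 8(i), each of these is a closed leader $C$ with $N(C)\subseteq F$. Conversely, every closed leader with $N(C)\subseteq F$ is a component of $G-F$ with no active vertex. So we must count the closed terminal leaders with $N(C)\subseteq F$.

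The decoder can count the open terminal leaders with $N(C)\subseteq F$ from their records. It therefore suffices to count all terminal leaders with $N(C)\subseteq F$ and then subtract. These leaders are of three kinds.

* *Roots.* They have $N(C)=\emptyset$, and item 3 gives their number.
* *Non-preferred leaders that are not roots.* Those with $N(C)\subseteq F$ correspond to the members of $\mathcal E$ contained in $F$. Item 2 gives their number.
* *Preferred leaders.* If $N(C)\subseteq F$, then by (H0) the parent of $C$ contains some $x\in F$. So the record of $C$ appears in item 4 of the label of $x$. The decoder collects these records, removes duplicates, and tests $N(C)\subseteq F$ for each.

Adding the two counts gives the number of components of $G-F$ that contain a terminal. The set $F$ separates the terminals exactly when this number is at least 2. ∎

## 7. Proof of Theorem 3

Suppose all labels have at most $\ell$ bits. Let $\mathcal G$ be a family of instances that share a vertex set $S$, such that any two instances differ on some query $F\subseteq S$. The labels of $S$ then determine the instance. There are fewer than $2^{\ell+1}$ possible labels, so
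$$\ell+1\ge\frac{\log_2|\mathcal G|}{|S|}.\tag{6}$$

**The term $\log n$.** Let $m=\lfloor n/2\rfloor-1$. For a permutation $\pi$ of $\{1,\dots,m\}$, form the layers
$$\{s\},\ \{a_1,b_{\pi(1)}\},\ \dots,\ \{a_m,b_{\pi(m)}\},\ \{t\}.$$
Join consecutive layers completely, and let $U=\{s,t\}$. The set $\{a_i,b_j\}$ separates $U$ if and only if $j=\pi(i)$. By (6),
$$\ell+1\ge\frac{\log_2(m!)}{2m}=\Omega(\log n).$$
This bound also covers the other two terms when they are bounded by a constant. We may therefore assume $f\ge 4$ in the next construction and $k\ge10$ in the last.

**The term $f$.** Let $m=\min\{\lfloor f/2\rfloor,\lfloor n/2\rfloor-1\}$. Take an arbitrary bipartite graph with sides $S_1,S_2$ of size $m$. Join a terminal $s$ to all of $S_1$ and a terminal $t$ to all of $S_2$. For $a\in S_1$ and $b\in S_2$, the set $(S_1\cup S_2)\setminus\{a,b\}$ separates $s$ from $t$ if and only if $ab$ is not an edge. By (6), $\ell+1\ge m/2=\Omega(f)$.

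**The term $k^{1-1/f}$.** Let $r=\lfloor k/5\rfloor\ge2$ and $g=\min\{f,r\}$. Let $S$ be a clique on $\lceil2g\,r^{1/g}\rceil$ vertices. The AM–GM inequality gives $g\,r^{1/g}\le r+g-1$, so $|S|\le4r$.

Choose any family of $r$ distinct $g$-element subsets of $S$. For each member of the family, add a new vertex whose neighborhood is that member. The graph has at most $5r\le k$ vertices, and we make all of them terminals.

A $g$-element set $F\subseteq S$ disconnects the graph if and only if it belongs to the family. If it belongs, it isolates the corresponding new vertex. If not, every new vertex keeps a neighbor in the clique $S\setminus F$.

Since $\binom{|S|}{g}\ge(|S|/g)^g\ge2^gr$, there are at least $\binom{2^gr}{r}\ge2^{gr}$ families. Also $|S|\le3g\,r^{1/g}$. So (6) gives
$$\ell+1\ge\tfrac13\,r^{1-1/g}.$$
If $g=f$, this is $\Omega(k^{1-1/f})$. If $g=r$, it is at least $r/6=\Omega(k)$. ∎
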